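\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\C{{\mathcal C}}
\def\K{{\mathcal K}}
\def\V{{\mathcal V}}
\def\W{{\mathcal W}}
\def\PP{{\mathcal P}}
\def\T{{\mathcal T}}
\def\lc{\lesssim}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}
\def\av#1{\langle #1\rangle}

\begin{document}

\title[Monotone symbols and convex sets]{The Calder\'on commutator, monotone symbols\\ and convex sets as bilinear multipliers}
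\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that every bounded function on $\R^2$ which increases in one variable and decreases in the other is a bilinear Fourier multiplier from $L^{p_1}\times L^{p_2}$ to $L^p$ for $1<p_1,p_2<\infty$ and $p>2/3$. No smoothness is assumed, and $2/3$ cannot be lowered. Calder\'on's theorem on the first commutator is a special case. We deduce that the characteristic function of every planar convex set is a bilinear multiplier for $1<p_1,p_2,p<\infty$, with a bound independent of the set. For the disc this is the exact range.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Lai20}, Lai proved weighted multilinear estimates for the maximal higher order Calder\'on commutator. Results of this kind go back to Calder\'on's theorem on the first commutator. Our aim is to show that this theorem follows from the monotonicity of the symbol alone, and to use the same principle to solve the bilinear multiplier problem for convex sets. We first recall the definitions and the history.

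For a bounded function $m$ on $\R^2$ and Schwartz functions $f_1,f_2$ on $\R$, put
\[
T_m(f_1,f_2)(x)=\iint m(\xi_1,\xi_2)\hat f_1(\xi_1)\hat f_2(\xi_2)e^{2\pi ix(\xi_1+\xi_2)}d\xi_1d\xi_2 .
\]
The estimate in question is
\begin{equation}\label{e:main}
\|T_m(f_1,f_2)\|_{p}\leq C\|m\|_\infty\|f_1\|_{p_1}\|f_2\|_{p_2},\qquad \frac1p=\frac1{p_1}+\frac1{p_2}.
\end{equation}
For commutators it is natural to write the symbol in terms of the output and input frequencies, so we also set
\[
\C_m[b,f](x)=\iint m(\zeta,\xi)\,\hat b(\zeta-\xi)\hat f(\xi)e^{2\pi ix\zeta}d\xi\, d\zeta .
\]
If $D=\frac1{2\pi i}\frac d{dx}$, then the first Calder\'on commutator is
\begin{equation}\label{e:cal}
[\,|D|,A]f=\C_m[DA,f],\qquad m(\zeta,\xi)=\frac{|\zeta|-|\xi|}{\zeta-\xi}=\int_0^1\operatorname{sgn}\big(t\zeta+(1-t)\xi\big)dt .
\end{equation}
Calder\'on \cite{Cal65} proved that it is bounded on $L^2$ when $A$ is Lipschitz.

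Formula \eqref{e:cal} led him to the multipliers given by half-planes, that is, to the bilinear Hilbert transforms. Lacey and Thiele \cite{LT97}, \cite{LT99} proved \eqref{e:main} for a half-plane when $p_1,p_2>1$ and $2/3<p<\infty$, provided that its boundary is not parallel to one of the three degenerate lines $\xi_1=0$, $\xi_2=0$, $\xi_1+\xi_2=0$. Bounds which are uniform in the direction are due to Thiele \cite{Thi02}, Grafakos and Li \cite{GL04}, Li \cite{Li06}, and Uraltsev and Warchalski \cite{UW22}.

Much less is known when the boundary is curved. Muscalu \cite{Mus00} treated certain curves under conditions on their tangents. Grafakos and Li \cite{GL06} proved \eqref{e:main} for the disc in the local $L^2$ range $2\leq p_1,p_2,p'<\infty$. Demeter and Gautam \cite{DG12} went outside this range for a lacunary polygon. Chen, Hsu and Lin \cite{CHL24} considered, in the local $L^2$ range, singularities along Lipschitz curves which stay away from the degenerate directions. The question whether every convex set is a bilinear multiplier was studied by Saari and Thiele \cite{ST23}. They obtained local $L^2$ bounds for the paraproducts attached to an exponential boundary and to multi-lacunary ones.

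We impose no regularity and no transversality. Call a real function $m$ on $\R^2$ \emph{monotone} if it is nondecreasing in $\xi_1$ and nonincreasing in $\xi_2$. Our main results are the following.

\begin{theorem}\label{t:mono}
Let $1<p_1,p_2<\infty$ and $\frac1p=\frac1{p_1}+\frac1{p_2}$.

{\rm (i).} If $p>2/3$, then \eqref{e:main} holds for every bounded monotone function $m$, with $C$ depending only on $p_1$ and $p_2$.

{\rm (ii).} If $p<2/3$, then there is no such constant.
\end{theorem}

\begin{theorem}\label{t:convex}
Let $1\leq p_1,p_2\leq\infty$ and $\frac1p=\frac1{p_1}+\frac1{p_2}$.

{\rm (i).} If $1<p_1,p_2,p<\infty$, then \eqref{e:main} holds for $m=\chi_\K$, where $\K\subset\R^2$ is any convex set, with $C$ depending only on $p_1$ and $p_2$.

{\rm (ii).} For all other exponents, \eqref{e:main} fails when $\K$ is a disc.
\end{theorem}

\begin{cor}\label{c:comm}
Let $m(\zeta,\xi)$ be bounded, real and nondecreasing in each variable. If $1<q\leq\infty$, $1<p_1,p<\infty$ and $\frac1p=\frac1q+\frac1{p_1}$, then
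\[
\|\C_m[b,f]\|_p\leq C_{q,p_1}\|m\|_\infty\|b\|_q\|f\|_{p_1}.
\]
\end{cor}

\begin{remark}
\begin{enumerate}[(i).]
\item As far as we know, the bound for general convex sets was open for every choice of exponents, and the bound for the disc was open outside the local $L^2$ range.
\item The divided difference of a convex function is nondecreasing in each variable. Hence Corollary \ref{c:comm} contains Calder\'on's theorem. For $q=\infty$ and $p=2$ it says that a bounded convolution operator on $L^2(\R)$ stays bounded when its kernel is cut off along an arbitrary decreasing curve. Cuts along straight lines were treated by Bonami and Bruna \cite{BB99}.
\item By integration over level sets, Theorem \ref{t:convex} (i) extends to every bounded quasi-concave symbol. By density, it also gives $T_{\chi_{R\K}}(f_1,f_2)\to f_1f_2$ in $L^p$ as $R\to\infty$, for all $f_j\in L^{p_j}$ and every convex neighborhood $\K$ of the origin.
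\item We do not use the boundedness of the bilinear Hilbert transform. Since half-planes are convex, we obtain a new proof of its uniform bounds for $1<p_1,p_2,p<\infty$.
\end{enumerate}
\end{remark}

Let us describe the method. The boundary of a level set of $m$ is a curve $(a_1(s),a_2(s))$ with $a_1,a_2$ nondecreasing. The corresponding operator is an iterated integral of the partial Fourier integrals of $f_1$ and $f_2$, run at the speeds $a_1$ and $a_2$; for $a_1=a_2$ this point of view is taken in \cite{DMT17}. By the variation norm Carleson theorem \cite{OSTTW12}, which is our only deep tool, these paths have finite $r$-variation for $r>2$, whatever the speeds are. That theorem was brought into the convex set problem in \cite{ST23}. It just misses Young's condition $\frac1{r_1}+\frac1{r_2}>1$ for the iterated integral \cite{You36}. Our observation is that the dual function $f_3$ provides a third path, and that the weaker condition $\frac1{r_1}+\frac1{r_2}+\frac1{r_3}>1$ is then sufficient. We prove a local form of the inequality
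\[
\Big|\int T_m(f_1,f_2)f_3\Big|\lc\|m\|_\infty\int\V f_1\cdot\V f_2\cdot\V f_3,
\]
where $\V$ stands for an enlarged variation operator that does not depend on $m$. For this we sort tiles into trees, as in \cite{Fef73} and \cite{LT97}. The main work is the estimate for one tree, along which the curve may pass from horizontal to vertical and back any number of times.

Section \ref{s:pre} contains the bound for $\V$ and two localization lemmas. Theorem \ref{t:mono} is proved in Section \ref{s:mono}. There we treat one tree in Subsection \ref{s:tree}, general families of tiles in Subsection \ref{s:sum}, and the weak type estimates and interpolation in Subsection \ref{s:weak}. Theorem \ref{t:convex} and Corollary \ref{c:comm} are deduced in Section \ref{s:convex}.

\vskip0.24cm
\textbf{Notation}. We write $X\lc Y$ if $X\leq CY$ with $C$ depending only on the exponents. Frequency intervals are closed, and we call them disjoint when their interiors are. Spatial dyadic intervals are half-open. The interval $cI$ has the same center as $I$ and length $c|I|$. The mean of $g$ over $I$ is $\av g_I$, and $M$ is the uncentered Hardy--Littlewood maximal operator. The \emph{spectrum} of a function is the support of its Fourier transform. The operator $\Delta_\alpha$ has the multiplier $\chi_\alpha$. Fix a smooth even function $\psi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $L_k$ have the multiplier $\psi(2^{-k}\xi)$, and put
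\[
Q_k=L_k-L_{k-1},\qquad \tilde Q_k=L_{k+1}-L_{k-3}.
\]

\section{Some Preliminary Lemmas}\label{s:pre}

We begin with the operators which will control the trilinear form.

\begin{definition}
Let $f\in L^1\cap L^\infty$ and $2<r<\rho<\infty$. For an interval $\alpha$ set
\[
V_rf(x,\alpha)=\sup\Big(\sum_i|\Delta_{\beta_i}f(x)|^r\Big)^{1/r},
\]
the supremum being over finite families of disjoint bounded intervals $\beta_i\subset\alpha$. For bounded $\alpha$ set
\[
V_r^*f(x,\alpha)=\int\frac{|\alpha|\,V_rf(y,\alpha)}{(1+|\alpha||x-y|)^{10}}dy .
\]
Finally, with the supremum over finite families of disjoint bounded intervals,
\[
\V_{r,\rho}f(x)=\sup\Big(\sum_iV^*_rf(x,\alpha_i)^\rho\Big)^{1/\rho}.
\]
\end{definition}

The function $\alpha\mapsto V_rf(x,\alpha)^r$ is superadditive. All the functions $\Delta_\beta f$ with $\beta\subset\alpha$ are reproduced by convolution with one modulated Schwartz function of width $1/|\alpha|$. So Minkowski's inequality gives
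\begin{equation}\label{e:const}
V_rf(y,\alpha)\lc V^*_rf(y,\alpha)\leq(1+|\alpha||x-y|)^{10}\,V_r^*f(x,\alpha).
\end{equation}

\begin{lemma}[see \cite{OSTTW12}]\label{l:osttw}
If $2<r<\infty$ and $r'<p<\infty$, then $\|V_rf(\cdot,\R)\|_p\lc\|f\|_p$.
\end{lemma}

\begin{lemma}\label{l:V}
If $2<r<\rho<\infty$ and $r'<p<\infty$, then $\|\V_{r,\rho}f\|_p\lc\|f\|_p$.
\end{lemma}

\begin{proof}
We drop $f,r,\rho$ from the notation and write $V(x)=V(x,\R)$. By continuity in the endpoints and monotone convergence, we may restrict the intervals $\alpha_i$ in the definition of $\V$ to a fixed finite family. Fix an integer $q>p$ and a number $t>0$. Put
\[
G=\{MV\leq t\},\qquad g=\min(MV,t).
\]
Let $N_\lambda(x)$ be the largest number of disjoint intervals $\alpha$ of our family with $V^*(x,\alpha)>\lambda$. We claim that
\begin{equation}\label{e:N}
\|N_\lambda\|_{L^q(G)}\lc\lambda^{-r}\|g\|_{qr}^r .
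\end{equation}

Suppose that $x\in G$ and $V^*(x,\alpha)>\lambda$. Let $I\ni x$ be the dyadic interval with $1\leq|I||\alpha|<2$, and write $\bar n=1+|n|$ for $n\in\Z$. For some $n$, the interval $J=I+n|I|$ satisfies
\begin{equation}\label{e:rect}
1\leq|J||\alpha|<2,\qquad \av{V(\cdot,\alpha)}_J\geq c\bar n^8\lambda,\qquad \av V_J\leq\bar nt,
\end{equation}
where $c>0$ is an absolute constant.

Fix $n$. There are finitely many rectangles $J\times\alpha$ with $J$ dyadic which satisfy \eqref{e:rect}. Go through them in order of increasing $|\alpha|$, and select a rectangle if it does not overlap those already selected. Call the selected ones $J_i\times\alpha_i$, and put $\nu=\sum_i\chi_{J_i}$. For every rectangle in \eqref{e:rect} there is an $i$ such that $J\subset J_i$ and $\alpha$ contains an endpoint of $\alpha_i$. Hence this value of $n$ contributes at most $4\sum_i\chi_{3\bar nJ_i}$ to $N_\lambda$ on $G$. By duality and the boundedness of $M$ on $L^{q'}$, this function has $L^q$ norm $\lc\bar n\|\nu\|_q$.

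Let $\nu_i$ be the number of indices $i'$ with $J_{i'}\supset J_i$. Then $\nu_i\leq\nu$ on $J_i$, and $\nu^q\leq q\sum_i\nu_i^{q-1}\chi_{J_i}$. For each $y$, the intervals $\alpha_i$ with $y\in J_i$ are disjoint. By \eqref{e:rect}, H\"older's inequality and superadditivity,
\[
\bar n^8\lambda\int\nu^q\lc\int\nu^{q-1}\sum_i\chi_{J_i}V(\cdot,\alpha_i)\leq\int\nu^{q-\frac1r}V .
\]
Each set $\{\nu>s\}$, $s\geq0$, is a disjoint union of intervals $J_i$, and $\av V_{J_i}\leq\bar n\inf_{J_i}g$. So the last integral is at most
\[
\bar n\int\nu^{q-\frac1r}g\leq\bar n\|\nu\|_q^{q-\frac1r}\|g\|_{qr}.
\]
Thus $\|\nu\|_q\lc(\bar n^7\lambda)^{-r}\|g\|_{qr}^r$, and summation over $n$ proves \eqref{e:N}.

On $G$ we have $V^*(x,\alpha)\leq Ct$ for all $\alpha$. Therefore $\V^\rho\lc\sum_\lambda\lambda^\rho N_\lambda$ on $G$, where $\lambda$ runs over the numbers $2^{-l}Ct$, $l\geq1$. Since $\rho>r$, \eqref{e:N} gives $\|\V^\rho\|_{L^q(G)}\lc t^{\rho-r}\|g\|_{qr}^r$. It follows that
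\[
|\{\V>t\}|\leq|G^c|+|G\cap\{\V>t\}|\lc t^{-qr}\int\min(MV,t)^{qr}.
\]
Multiply by $t^{p-1}$ and integrate in $t$. As $p<qr$, we get $\|\V\|_p\lc\|MV\|_p$, and Lemma \ref{l:osttw} finishes the proof.
\end{proof}

The next two lemmas localize Littlewood--Paley arguments to the spatial part of a tree.

\begin{definition}
Let $I_0$ be a dyadic interval of length $2^{-k_0}$. A \emph{stopping sequence} is a decreasing sequence of sets $E_k\subset I_0$, $k\geq k_0$, such that $E_k$ is a union of dyadic intervals of length $2^{-k}$ and is empty for large $k$. Indices with $E_k=\emptyset$ are ignored. Put
\[
d_k(x)=2^k\dist(x,E_k).
\]
A sequence of functions $(v_k)$ is \emph{tame} if $|v_k|\leq C(1+d_k)^C$. A sequence $(\phi_k)$ is a \emph{bump sequence} if the functions $2^{-k}\phi_k(2^{-k}\cdot)$ form a bounded subset of the Schwartz class.
\end{definition}

Note that $d_{k+1}\geq2d_k$. Products of tame sequences are tame, and so is $(v_k*\phi_k)$. In the two lemmas below the constants depend on the bounds in this definition.

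\begin{lemma}\label{l:comm}
Let $(v_k)$ be tame and let $(\phi_k)$ be a bump sequence. Then
\begin{gather}
\sum_k\big\|\chi_{E_k}(v_k*\phi_k)-(\chi_{E_k}v_k)*\phi_k\big\|_1\lc|I_0|,\label{e:c1}\\
\sum_k\int_{E_k}|v_k*\phi_k|^2\lc|I_0|+\sum_k\int_{E_k}|v_k|^2.\label{e:c2}
\end{gather}
If the spectrum of $v_k$ lies in $\{2^{k-1}\leq|\xi|\leq2^{k+1}\}$, then
\begin{equation}\label{e:c3}
\Big\|\sum_k\chi_{E_k}v_k\Big\|_1\lc|I_0|+|I_0|^{1/2}\Big(\sum_k\int_{E_k}|v_k|^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The set $\{1/4<d_k<1/2\}$ has measure $2^{-k-2}\#\partial E_k$. These sets are disjoint and lie in $3I_0$. Hence $\sum_k2^{-k}\#\partial E_k\lc|I_0|$. The $k$-th term of \eqref{e:c1} is at most
\[
\iint|\chi_{E_k}(x)-\chi_{E_k}(y)|\,|v_k(y)|\,|\phi_k(x-y)|\,dxdy\lc\int_{E_k^c}(1+d_k)^{-2}\lc2^{-k}\#\partial E_k,
\]
because one of the points $x,y$ lies in $E_k$, so that $d_k(x),d_k(y)\leq2^k|x-y|$. This proves \eqref{e:c1}. Only the decay of $\phi_k$ was used, so we may apply \eqref{e:c1} to $|v_k|^2$ and $|\phi_k|$. Since $|v_k*\phi_k|^2\lc|v_k|^2*|\phi_k|$, this gives \eqref{e:c2}.

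In \eqref{e:c3} we have $v_k=\tilde Q_kv_k$. By \eqref{e:c1}, the left side is at most
\[
C|I_0|+\Big\|\sum_k\tilde Q_k(\chi_{E_k}v_k)\Big\|_{L^1(I_0)}.
\]
Now use the Cauchy--Schwarz inequality and Plancherel's theorem.
\end{proof}

The following is a version of the phase plane projections of Muscalu, Tao and Thiele \cite{MTT02}. The device of cutting off a primitive is taken from Fraccaroli, Saari and Thiele \cite{FST22}.

\begin{lemma}\label{l:proj}
Let $u\in L^\infty$ and suppose that $(L_{k+3}u)$ is tame. Then there is a function $\tilde u$ with $|\tilde u|\lc\chi_{11I_0}$ such that
\begin{equation}\label{e:p1}
\sum_k\int_{E_k}|(u-\tilde u)*\phi_k|\lc|I_0|
\end{equation}
for every bump sequence with $\supp\hat\phi_k\subset[-2^{k+2},2^{k+2}]$. If moreover $\hat\phi_k$ vanishes on $[-2^{k-3},2^{k-3}]$, then
\begin{equation}\label{e:p2}
\sum_k\int_{E_k}|u*\phi_k|^2\lc|I_0|.
\end{equation}
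\end{lemma}

\begin{proof}
Put $u_k=L_{k+3}u$. For $k>k_0$, the spectrum of $u_k-u_{k-1}$ lies in $\{2^{k+2}\leq|\xi|\leq2^{k+4}\}$. Let $U_k$ be its primitive with the same spectrum. Then $(2^kU_k)$ is tame.

Choose smooth functions $0\leq\eta_k\leq1$ with $\eta_k=1$ where $d_k\leq3$, $\eta_k=0$ where $d_k\geq5$, and $|\eta_k'|\lc2^k$. Then $\eta_{k+1}\leq\eta_k$, and the sets $Z_k=\{3\leq d_k\leq5\}$ are disjoint and have total measure $\lc|I_0|$. Define
\[
\tilde u_k=\eta_{k_0}u_{k_0}+\sum_{k_0<l\leq k}(\eta_lU_l)'
=\sum_{k_0\leq l<k}(\eta_l-\eta_{l+1})u_l+\eta_ku_k+\sum_{k_0<l\leq k}\eta_l'U_l .
\]
The second expression shows that $|\tilde u_k|\lc\chi_{11I_0}$ and that $\tilde u_k=u_k$ on $E_k$. Let $\tilde u=\tilde u_{k_1}$, where $k_1$ is the last index with $E_{k_1}\neq\emptyset$. We have
\[
(u-\tilde u)*\phi_k=(u_k-\tilde u_k)*\phi_k-\sum_{k<l\leq k_1}(\eta_lU_l)*\phi_k' .
\]
The sequence $(u_k-\tilde u_k)$ is tame and vanishes on $E_k$, so \eqref{e:c1} takes care of the first term.

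For $l>k$, the function $y\mapsto U_l(y)\phi_k'(x-y)$ has spectrum in $\{2^{l+1}\leq|\xi|\leq2^{l+5}\}$. Its convolution with $\kappa(2^l\cdot)$ is therefore a primitive of it, for a fixed Schwartz function $\kappa$. Integration by parts gives
\[
(\eta_lU_l)*\phi_k'(x)=-\iint\eta_l'(z)\,\kappa(2^l(z-y))\,U_l(y)\,\phi_k'(x-y)\,dydz .
\]
For $z\in Z_l$ we have $\int|\kappa(2^l(z-y))U_l(y)|dy\lc2^{-2l}$. Hence $\|(\eta_lU_l)*\phi_k'\|_1\lc2^{k-l}|Z_l|$. Summing over $k<l$ and then over $l$, we obtain \eqref{e:p1}.

Finally, $|(u-\tilde u)*\phi_k|\lc1$ on $E_k$. So \eqref{e:p2} follows from \eqref{e:p1} and Plancherel's theorem for $\tilde u$.
\end{proof}

\section{Proof of Theorem \ref{t:mono}}\label{s:mono}

\subsection{Monotone curves and tiles}\label{s:tiles}

Fix exponents with
\begin{equation}\label{e:exp}
2<r_j<\rho_j<\infty\quad(j=1,2,3),\qquad\frac1{\rho_1}+\frac1{\rho_2}+\frac1{\rho_3}>1.
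\end{equation}
In particular $\frac1{r_1}+\frac1{r_2}>\frac1{\rho_1}+\frac1{\rho_2}>\frac12$. Let $\hat f_1,\hat f_2\in C_c^\infty$ and $f_3\in L^1\cap L^\infty$. We abbreviate
\[
V_j=V_{r_j}f_j,\qquad V_j^*=V_{r_j}^*f_j,\qquad \V_j=\V_{r_j,\rho_j}f_j .
\]

A \emph{monotone curve} is a pair of nondecreasing functions $a_1,a_2$ on $\R$ with $a_1(s)+a_2(s)=s$. Both are then continuous. Fix such a curve and put $a_3(s)=-s$. For an interval $K$ and $j=1,2$, write $f_{j,K}=\Delta_{a_j(K)}f_j$. If $\omega$ is a dyadic interval with left half $\omega^-$ and right half $\omega^+$, set
\[
A_\omega=f_{1,\omega^+}f_{2,\omega^-}.
\]
This function is integrable, and its spectrum lies in $a_1(\omega)+a_2(\omega)=\omega$. Let $\Pi_\omega$ have the multiplier $\psi(2(\xi+c_\omega)/|\omega|)$, where $c_\omega$ is the center of $\omega$. It equals $1$ on $a_3(\omega)$ and is supported in $a_3(2\omega)$. Writing it as a superposition of characteristic functions of intervals, we see that
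\begin{equation}\label{e:Pi}
|\Pi_\omega f_3(x)|\lc V_3(x,a_3(2\omega)).
\end{equation}

A \emph{tile} is a pair $P=(I,\omega)$ of dyadic intervals with $|I||\omega|=1$. For a tile $P$ and a finite set of tiles $\PP$, put
\[
\Lambda_P=\int_IA_\omega\,\Pi_\omega f_3,\qquad\Lambda_\PP=\sum_{P\in\PP}\Lambda_P .
\]
For fixed $\omega$, the sum of $\Lambda_P$ over all $I$ is $\int A_\omega f_3$.

Let $\omega^*=201\omega$. We write $(I,\omega)\leq(I',\omega')$ if $I\subset I'$ and $\omega^*\supset\omega'^*$. A set of tiles is \emph{order convex} if it contains every tile lying between two of its members. A \emph{tree} is a finite order convex set with a greatest element, called its \emph{top}. For $j=1,2,3$, define the \emph{sizes} of $P=(I,\omega)$ by
\[
\sigma_j(P)=\inf_{x\in I}\ \sup_{\alpha\subset a_j(\omega^*)}V_j^*(x,\alpha).
\]
If $P\leq P'$, then $\sigma_j(P)\geq\sigma_j(P')$. Every interval $\alpha$ in this supremum has $|\alpha||I|\leq201$. So \eqref{e:const} gives
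\begin{equation}\label{e:size}
V_j(y,\alpha)\lc\sigma_j(P)(1+|\alpha||x-y|)^{10}\qquad(x\in I,\ y\in\R,\ \alpha\subset a_j(\omega^*)).
\end{equation}
It will be important that this bound holds at the spatial scale $1/|\alpha|$, which may be much larger than $|I|$.

\begin{lemma}\label{l:anti}
Given $x,s\in\R$, a set of pairwise incomparable tiles has $O(1)$ members with $x\in I$ and $s\in\omega^*$.
\end{lemma}

\begin{proof}
Take finitely many such members. None of their intervals $\omega^*$ contains another. Let $\omega_1$ be a shortest one among the intervals $\omega$. There are $O(1)$ members with $|\omega|\leq|\omega_1^*|$. For any other member, $\omega^*$ meets $\omega_1^*$ without containing it, so an endpoint of $\omega^*$ lies in $\omega_1^*$. This endpoint is a multiple of the least power of $2$ exceeding $|\omega_1^*|$, and $\omega_1^*$ contains at most one such point. Among three intervals with a common endpoint, two are nested. Hence there are at most two other members.
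\end{proof}

\subsection{Case: the tiles form a tree}\label{s:tree}

\begin{prop}\label{p:tree}
If $\T$ is a tree with top $(I_0,\omega_0)$, then
\[
|\Lambda_\T|\lc|I_0|\prod_{j=1}^3\max_{P\in\T}\sigma_j(P).
\]
\end{prop}

\begin{proof}
By homogeneity we assume that all sizes are at most $1$. Pick $s_0\in\omega_0$ which is not a dyadic rational. Replace $a_j(s)$ by $a_j(s+s_0)-a_j(s_0)$ and $f_j(x)$ by $e^{-2\pi ia_j(s_0)x}f_j(x)$, and translate the frequency grid by $-s_0$. This changes neither $\Lambda_P$ nor the sizes. So we may assume that $a_j(0)=0$, that $0\in\omega_0$, and that $0$ is not an endpoint of any interval of the frequency grid. Let $|I_0|=2^{-k_0}$.

Call $\omega$, and any tile $(I,\omega)$, \emph{inner} if $0\in3\omega$, and \emph{outer} otherwise. There are three inner intervals of each length $2^k$. Their union contains $[-2^k,2^k]$ and lies in $(-2^{k+1},2^{k+1})$. The parent of an inner interval is inner.

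\subsubsection*{Step 1: The outer tiles}
Fix $x\in I_0$ and consider the outer tiles of $\T$ with $x\in I$. For each of them $0\in\omega^*\setminus3\omega$, so $2\omega$ lies in $\{|\omega|/2\leq|s|\leq102|\omega|\}$. Hence the intervals $2\omega$ have bounded overlap, and they split into $O(1)$ disjoint families. The intervals $\omega^*$ all contain $0$, so their union $K$ is covered by two of them. Thus $V_j(x,a_j(K))\lc1$ by \eqref{e:size}. By \eqref{e:Pi}, H\"older's inequality and $\sum_j1/r_j>1$,
\[
\sum_\omega|A_\omega(x)\,\Pi_\omega f_3(x)|\lc\prod_{j=1}^3\Big(\sum_\omega V_j(x,a_j(2\omega))^{r_j}\Big)^{1/r_j}\lc1 .
\]
So the outer tiles contribute $O(|I_0|)$.

\subsubsection*{Step 2: The stopping sequence}
For an inner interval $\omega$ of length $2^k$ we have
\[
[-99\cdot2^k,99\cdot2^k]\subset\omega^*\subset[-102\cdot2^k,102\cdot2^k].
\]
Hence two inner tiles are comparable whenever their spatial intervals are strictly nested. Let $E_k$ be the union of the intervals $I$ of length $2^{-k}$ which carry an inner tile of $\T$. If $I$ is such an interval and $I\subsetneq I'\subsetneq I_0$, then by order convexity all three inner tiles over $I'$ belong to $\T$. Thus $(E_k)$ is a stopping sequence with $E_{k_0}=I_0$. By \eqref{e:size},
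\begin{equation}\label{e:H}
V_j(y,\alpha)\lc(1+|\alpha||x-y|)^{10}\quad\text{if }x\in E_k,\ \alpha\subset a_j([-2^{k+6},2^{k+6}]).
\end{equation}
A function $f_{1,K}f_{2,K'}$ with intervals $K,K'\subset[-2^{k+6},2^{k+6}]$ will be called a \emph{product of level $k$}. By \eqref{e:H}, any sequence of products of level $k$ is tame.

An inner tile over an interval $I\subset E_k$ of length $2^{-k}$ can be missing from $\T$ only if $I=I_0$ or $I\cap E_{k+1}=\emptyset$. The intervals of the second kind are disjoint, and each missing tile has $|\Lambda_P|\lc|I|$ by \eqref{e:Pi} and \eqref{e:H}. So it remains to prove that
\begin{equation}\label{e:inner}
\Big|\sum_k\ \sum_{\omega\text{ inner},\,|\omega|=2^k}\int_{E_k}A_\omega\,\Pi_\omega f_3\Big|\lc|I_0|.
\end{equation}

\subsubsection*{Step 3: Removal of $f_3$}
By \eqref{e:H}, the sequence $(L_{k+3}f_3)$ is tame. The kernels of the operators $\Pi_\omega$ in \eqref{e:inner} form three bump sequences, with spectra in $[-2^{k+2},2^{k+2}]$. Since $|A_\omega|\lc1$ on $E_k$, \eqref{e:p1} allows us to replace $f_3$ by a function $\tilde f_3$ with $|\tilde f_3|\lc1$, at the cost $O(|I_0|)$. The transpose of $\Pi_\omega$ fixes $A_\omega$. So by \eqref{e:c1} we may then drop $\Pi_\omega$, at the same cost.

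For $x\in I_0$, let $\tau(x)$ be the last $k$ with $x\in E_k$. We are reduced to proving
\begin{equation}\label{e:B}
\int_{I_0}|B_{\tau(x)}(x)|dx\lc|I_0|,\qquad B_k=\sum_{\omega\text{ inner},\ 2^{k_0}\leq|\omega|\leq2^k}A_\omega .
\end{equation}

\subsubsection*{Step 4: Reduction to positive frequencies}
Let $\W$ consist of $0$ and of the endpoints and midpoints of all inner intervals of length at least $2^{k_0}$. For $l\geq k_0$, each of the two intervals $\pm[2^l,2^{l+1}]$ contains at least one and at most $O(1)$ points of $\W$. There are $O(1)$ points of $\W$ in $[-2^{k_0},2^{k_0}]$. The set $\W$ cuts the line into \emph{cells} $w$, which we order from left to right. For an interval $K$ with endpoints in $\W$, put
\[
\A(K)=\sum_{\substack{w,w'\subset K\\ w>w'}}f_{1,w}f_{2,w'},\qquad
\A'(K)=\sum_{\substack{w,w'\subset K\\ w\leq w'}}f_{1,w}f_{2,w'} .
\]
Both functions have spectrum in $K$, and their sum is $f_{1,K}f_{2,K}$. If a point of $\W$ splits $K$ into a left part $K_1$ and a right part $K_2$, then
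\begin{equation}\label{e:chen}
\begin{split}
\A(K)&=\A(K_1)+\A(K_2)+f_{1,K_2}f_{2,K_1},\\
\A'(K)&=\A'(K_1)+\A'(K_2)+f_{1,K_1}f_{2,K_2}.
\end{split}
\end{equation}

In particular $\A(\omega)=\A(\omega^-)+\A(\omega^+)+A_\omega$ for inner $\omega$ with $|\omega|\geq2^{k_0}$. A half $\omega^\pm$ which is outer, or has length $2^{k_0-1}$, contains no point of $\W\setminus\{0\}$ in its interior. So $\A$ vanishes on it, except for the one half containing $0$, on which $\A$ is a single product. Iterating, we find that $B_k$ differs by this product from the sum of $\A(\omega)$ over the three inner intervals of length $2^k$. Using \eqref{e:chen} again, we get
\[
B_k=\A([0,w_k^+])+\A([w_k^-,0])+R_k .
\]
Here $w_k^+$ and $w_k^-$ are the largest and smallest points of $\W\cap[-2^{k+6},2^{k+6}]$, and $R_k$ is a signed sum of $O(1)$ products of level $k$. In particular $|R_k|\lc1$ on $E_k$.

The second term takes the form of the first if we reflect all frequencies and exchange the indices $1$ and $2$. So we consider only the first. Write
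\[
w_k=w_k^+\in[2^{k+5},2^{k+6}],\qquad\A_k=\A([0,w_k]),\qquad F_k=f_{1,[0,w_k]}f_{2,[0,w_k]}.
\]
We must show that
\begin{equation}\label{e:goal}
\int_{I_0}|\A_{\tau(x)}(x)|dx\lc|I_0| .
\end{equation}
From now on all frequencies are nonnegative. We put $f_j^+=\Delta_{[0,\infty)}f_j$.

\subsubsection*{Step 5: The Littlewood--Paley pieces of $\A_k$}
Set $\eps_l=0$ if $a_1(w_l)\geq w_l/2$, and $\eps_l=1$ otherwise. Thus
\begin{equation}\label{e:type}
a_1(w_l)\geq2^{l+4}\ \text{ if }\eps_l=0,\qquad a_2(w_l)\geq2^{l+4}\ \text{ if }\eps_l=1 .
\end{equation}
For $l\geq k_0+3$ choose $z_l\in\W\cap[2^{l-3},2^{l-2}]$ and put $K_l=[z_l,w_l]$. Define
\[
H_l=\begin{cases}
\phantom{-}\A(K_l)+\tilde Q_lf_1^+\cdot f_{2,[0,z_l]}&\text{if }\eps_l=0,\\
-\A'(K_l)-f_{1,[0,z_l]}\cdot\tilde Q_lf_2^+&\text{if }\eps_l=1 .
\end{cases}
\]
We claim that
\begin{equation}\label{e:key}
Q_l(\A_k-\eps_lF_k)=Q_lH_l\qquad(k_0+3\leq l\leq k).
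\end{equation}

Suppose that $\eps_l=0$. By \eqref{e:type}, $Q_l$ annihilates every term of $\A_k$ in which the cell of $f_1$ lies to the right of $w_l$. It also annihilates $\A([0,z_l])$. Hence by \eqref{e:chen},
\[
Q_l\A_k=Q_l\A(K_l)+Q_l(f_{1,K_l}f_{2,[0,z_l]}).
\]
In the last term $0\leq\xi_2\leq2^{l-2}$ and $2^{l-1}\leq\xi_1+\xi_2\leq2^{l+1}$. So only $\xi_1\in[2^{l-2},2^{l+1}]$ contributes. This interval lies in $a_1(K_l)$, and the multiplier of $\tilde Q_l$ equals $1$ on it. This gives \eqref{e:key}. If $\eps_l=1$, then $\A_k-F_k=-\A'([0,w_k])$, and the same argument applies with $f_1$ and $f_2$ exchanged.

Next we show that the two ends of the Littlewood--Paley expansion are bounded on $E_k$. For any $l$ we have $L_lF_k=L_l(\Delta_{\alpha_1}f_1\cdot\Delta_{\alpha_2}f_2)$, where $\alpha_j=[0,a_j(w_k)]\cap[0,2^{l+1}]$. Since $|\alpha_j|\leq2^{l+1}$, \eqref{e:H} yields
\begin{equation}\label{e:LF}
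|L_lF_k(x)|\lc1\qquad(x\in E_k,\ l\in\Z).
\end{equation}
Let $k\geq k_0+3$ and $l=k_0+2$. By \eqref{e:type}, $L_l(\A_k-\eps_lF_k)$ equals $L_l\A([0,w_l])$ or $-L_l\A'([0,w_l])$. These involve $O(1)$ products of level $l$. Together with \eqref{e:LF}, this gives $|L_{k_0+2}\A_k|\lc1$ on $E_k$. Also $1-L_k$ annihilates $\A([0,z_k])$, and $\A_k-\A([0,z_k])$ is a sum of $O(1)$ products of level $k$. So $|(1-L_k)\A_k|\lc1$ on $E_k$. We conclude that
\begin{equation}\label{e:dec}
\A_k(x)=\sum_{l=k_0+3}^kQ_lH_l(x)+\sum_{l=k_0+3}^k\eps_lQ_lF_k(x)+O(1)\qquad(x\in E_k).
\end{equation}
This also holds for $k<k_0+3$, when $\A_k$ is a sum of $O(1)$ products. In the last two steps, sums over $l$ start at $k_0+3$.

\subsubsection*{Step 6: Estimate of the terms $Q_lH_l$}
For $j=1,2$ and $l\geq k_0$, let $E_l^j$ be the union of the dyadic intervals of length $2^{-l}$ which meet some $E_k$ with $k\geq l$ and $a_j(w_k)\geq2^{l+4}$. Then $(E_l^j)$ is a stopping sequence and $E_l^j\subset E_l$. By \eqref{e:H},
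\begin{equation}\label{e:tamej}
\big(\Delta_{[0,2^{l+4}]}f_j\big)_l\ \text{ is tame with respect to }(E_l^j).
\end{equation}
Hence Lemma \ref{l:proj} applies to $f_j^+$, and \eqref{e:p2} gives
\begin{equation}\label{e:sq}
\sum_l\int_{E_l^j}|\tilde Q_lf_j^+|^2\lc|I_0| .
\end{equation}
By \eqref{e:type}, $E_l^1=E_l$ when $\eps_l=0$, and $E_l^2=E_l$ when $\eps_l=1$. It follows that $(H_l)$ is tame with respect to $(E_l)$.

Each $K_l$ consists of $O(1)$ cells, and the intervals $K_l$ have bounded overlap. Since $\frac1{r_1}+\frac1{r_2}>\frac12$, H\"older's inequality and \eqref{e:H} give
\[
\Big(\sum_{l\leq\tau(x)}|\A(K_l)(x)|^2+|\A'(K_l)(x)|^2\Big)^{1/2}\lc\prod_{j=1}^2V_j\big(x,[0,a_j(w_{\tau(x)})]\big)\lc1 .
\]
Also $|f_{j,[0,z_l]}|\lc1$ on $E_l$. With \eqref{e:sq} we obtain $\sum_l\int_{E_l}|H_l|^2\lc|I_0|$. Now \eqref{e:c2} and \eqref{e:c3} show that
\[
\Big\|\sum_l\chi_{E_l}Q_lH_l\Big\|_1\lc|I_0| .
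\]
This is the required bound for the first sum in \eqref{e:dec} at $k=\tau(x)$.

\subsubsection*{Step 7: Estimate of the terms $\eps_lQ_lF_k$}
Put $F=f_1^+f_2^+$ and $E_l'=E_l^1\cap E_l^2$. We have
\[
L_{l+3}F=L_{l+3}\big(\Delta_{[0,2^{l+4}]}f_1\cdot\Delta_{[0,2^{l+4}]}f_2\big).
\]
By \eqref{e:tamej}, this sequence is tame with respect to the stopping sequence $(E_l')$. So $|L_lF|\lc1$ on $E'_l$, and \eqref{e:p2} and \eqref{e:c3} give
\begin{equation}\label{e:F}
\Big\|\sum_l\eps_l\chi_{E_l'}Q_lF\Big\|_1\lc|I_0|.
\end{equation}
It now suffices to check that, for $x\in I_0$ and $k=\tau(x)$,
\begin{equation}\label{e:compare}
\sum_{l\leq k}\eps_lQ_lF_k(x)-\sum_l\eps_l\chi_{E_l'}(x)Q_lF(x)=O(1).
\end{equation}
Only indices $l\leq k$ occur here, since $E_l'\subset E_l$. Let $\mu=\min(a_1(w_k),a_2(w_k))$.

If $l\leq k$ and $2^{l+4}\leq\mu$, then $x\in E_l'$ and $Q_lF_k=Q_lF$. These terms cancel.

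If $l\leq k$ and $2^{l+4}>\mu$, then $a_j(w_l)<2^{l+4}$ for an index $j$ at which the minimum $\mu$ is attained. By \eqref{e:type}, $\eps_l$ takes the same value for all such $l$. These indices form an interval of integers, and so do those among them with $x\in E_l'$. Hence both remaining sums telescope. The first is $O(1)$ by \eqref{e:LF}. The second is $O(1)$ because the sets $E_l'$ decrease and $|L_lF|\lc1$ on $E_l'$.

This proves \eqref{e:compare}. Together with \eqref{e:dec}, Step 6 and \eqref{e:F}, it gives \eqref{e:goal}, and the proposition follows.
\end{proof}

\subsection{Case: the tiles form an order convex set}\label{s:sum}

\begin{prop}\label{p:sum}
Let $t>0$ and $\Omega=\{\V_1\V_2>t\}$. Let $\PP$ be a finite order convex set of tiles, none of which has its spatial interval contained in $\Omega$. Then
\[
|\Lambda_\PP|\lc\int\min(\V_1\V_2,t)\,\V_3 .
\]
\end{prop}

\begin{proof}
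A tile with a vanishing size has $\Lambda_P=0$. For $n=(n_1,n_2,n_3)\in\Z^3$, let
\[
\PP_n=\{P\in\PP:\ 2^{n_j-1}<\sigma_j(P)\leq2^{n_j}\text{ for }j=1,2,3\}.
\]
This set is order convex, because the sizes are monotone. List its maximal elements as $P_1,P_2,\dots$, and assign each $P\in\PP_n$ to the first $P_i$ with $P\leq P_i$. This splits $\PP_n$ into trees with tops $P_i=(I_i,\omega_i)$. Put $N_n=\sum_i\chi_{I_i}$. By Proposition \ref{p:tree},
\begin{equation}\label{e:sumtrees}
|\Lambda_\PP|\lc\int\sum_n2^{n_1+n_2+n_3}N_n(x)\,dx .
\end{equation}

Fix $x$ and $j$. For each $i$ with $x\in I_i$, there is an interval $\alpha_i\subset a_j(\omega_i^*)$ with $V_j^*(x,\alpha_i)>2^{n_j-1}$. By Lemma \ref{l:anti}, these $\omega_i^*$ split into $O(1)$ disjoint families. Since $a_j$ is monotone, so do the $\alpha_i$. Therefore
\begin{equation}\label{e:count}
N_n(x)\lc\big(2^{-n_j}\V_j(x)\big)^{\rho_j}.
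\end{equation}

Suppose that $x$ lies in the spatial interval of some tile of $\PP$, and let $I(x)$ be the smallest such interval. Since $I(x)\not\subset\Omega$, there is $x'\in I(x)$ with
\[
\V_1(x')\V_2(x')\leq\min(\V_1(x)\V_2(x),t).
\]
Moreover $N_n(x)\leq N_n(x')$ for every $n$. Put $v_1=\V_1(x')$, $v_2=\V_2(x')$ and $v_3=\V_3(x)$. By \eqref{e:count}, $N_n(x)\lc(2^{-n_j}v_j)^{\rho_j}$ for each $j$. As $N_n(x)$ is an integer, it vanishes unless $2^{n_j}\lc v_j$ for all $j$.

By \eqref{e:exp} we can choose $\theta_j>0$ with $\sum_j\theta_j=1$ and $\theta_j\rho_j<1$. The integrand in \eqref{e:sumtrees} is then at most a constant times
\[
\prod_{j=1}^3\ \sum_{2^{n_j}\lc v_j}2^{n_j}(2^{-n_j}v_j)^{\theta_j\rho_j}\lc v_1v_2v_3 .\qedhere
\]
\end{proof}

\subsection{Weak type estimates and interpolation}\label{s:weak}

Let $1<p_1,p_2<\infty$ and $p>2/3$, and put $q=\max(p,2)$. Then
\[
\frac1{\max(p_1',2)}+\frac1{\max(p_2',2)}+\frac1q>1 .
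\]
Indeed, if $p>2$, the first two terms equal $1/2$. If $p\leq2$, then $q=2$, and the inequality is clear unless $p_1,p_2<2$, in which case it reads $p>2/3$. So we may choose the exponents in \eqref{e:exp} with $r_1>p_1'$, $r_2>p_2'$ and $r_3>q$. Lemma \ref{l:V} gives
\begin{equation}\label{e:Vb}
\|\V_1\V_2\|_p\lc\|f_1\|_{p_1}\|f_2\|_{p_2},\qquad\|\V_3\|_{q'}\lc\|f_3\|_{q'} .
\end{equation}

\begin{prop}\label{p:weak}
If $m$ is bounded and monotone and $\hat f_1,\hat f_2\in C_c^\infty$, then
\[
\|T_m(f_1,f_2)\|_{L^{p,\infty}}\lc\|m\|_\infty\|f_1\|_{p_1}\|f_2\|_{p_2}.
\]
\end{prop}

\begin{proof}
Constant symbols are covered by H\"older's inequality, so we assume that $0\leq m\leq1$. The class of such monotone symbols is invariant under dilations and translations. By the usual dual description of $L^{p,\infty}$, it is enough to prove the following. If $\|f_1\|_{p_1}=\|f_2\|_{p_2}=1$ and $|E|=1$, then there is $E'\subset E$ with $|E'|\geq1/2$ such that
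\begin{equation}\label{e:dual}
\Big|\int T_m(f_1,f_2)f_3\Big|\lc1\qquad\text{whenever }|f_3|\leq\chi_{E'} .
\end{equation}
After modulation, we may also assume that $\hat f_1,\hat f_2$ are supported in $(0,R)$, where $R$ is a power of $2$.

\subsubsection*{Step 1: The exceptional set}
By \eqref{e:Vb}, there is a constant $t$ such that $\Omega=\{\V_1\V_2>t\}$ has measure at most $1/6$. Let $J$ run over the maximal dyadic intervals contained in $\Omega$, and put $E'=E\setminus\bigcup_J3J$. This set does not depend on $m$. Since $m=\int_0^1\chi_{\{m>\lambda\}}d\lambda$, it suffices to prove \eqref{e:dual} when $m=\chi_U$ is a monotone characteristic function.

\subsubsection*{Step 2: Decomposition of the symbol}
The function $s\mapsto\inf\{\xi:(\xi,s-\xi)\in U\}$ is nondecreasing and $1$-Lipschitz, unless it is identically $\pm\infty$. For $0\leq s\leq2R$, let $a_1(s)$ be the point of $[\max(0,s-R),\min(s,R)]$ nearest to its value. Extend $a_1$ to $\R$ with slope $1/2$, and put $a_2(s)=s-a_1(s)$. This is a monotone curve, and $a_j([0,2R])=[0,R]$. Inside $(0,R)^2$, the set $U$ agrees almost everywhere with $\{\xi_1>a_1(\xi_1+\xi_2)\}$.

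Almost every point of this square has a unique representation $(a_1(s_1),a_2(s_2))$, with $s_1\neq s_2$ and neither of them a dyadic rational. Apart from a null set, the point lies in $U$ exactly when $s_1>s_2$. This happens exactly when $s_1\in\omega^+$ and $s_2\in\omega^-$ for some dyadic $\omega$, which is then unique. By dominated convergence on the Fourier side,
\[
\int T_m(f_1,f_2)f_3=\lim_{N\to\infty}\sum_{2^{-N}\leq|\omega|\leq2^N}\int A_\omega f_3 ,
\]
where $A_\omega=0$ unless $\omega\subset[0,2R]$. So it is enough to bound $\Lambda_\PP$ uniformly in $N$ and $N'$, where $\PP$ is the set of tiles with
\[
2^{-N}\leq|\omega|\leq2^N,\qquad\omega^*\cap[0,2R]\neq\emptyset,\qquad I\subset[-N',N'] .
\]
This set is finite and order convex.

\subsubsection*{Step 3: Tiles not contained in the exceptional set}
The tiles of $\PP$ with $I\not\subset\Omega$ form an order convex set. By Proposition \ref{p:sum}, \eqref{e:Vb} and $q\geq p$, they contribute at most
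\[
C\,\|\min(\V_1\V_2,t)\|_q\|\V_3\|_{q'}\lc1 .
\]

\subsubsection*{Step 4: Tiles contained in the exceptional set}
Let $I\subset J$ with $|I|=2^{-l}|J|$, and let $y\in I$. The parent of $J$ contains a point $x'\notin\Omega$. By \eqref{e:const} and $\frac1{\rho_1}+\frac1{\rho_2}>\frac12$,
\[
\Big(\sum_{|\omega|=1/|I|}|A_\omega(y)|^2\Big)^{1/2}\lc2^{20l}\,\V_1(x')\V_2(x')\lc2^{20l}.
\]
On the other hand, the numbers $\Pi_\omega f_3(y)$ with $|\omega|=1/|I|$ are the values
\[
\int f_3(y-|I|z)\phi(z)e^{-2\pi inz}dz,\qquad n\in\Z,
\]
for a fixed Schwartz function $\phi$. The integrand vanishes for $|z|<2^l$, since $f_3=0$ on $3J$. Periodization and Parseval's identity give
\[
\Big(\sum_{|\omega|=1/|I|}|\Pi_\omega f_3(y)|^2\Big)^{1/2}\lc2^{-21l}.
\]
Hence these tiles contribute at most $C\sum_J\sum_{l\geq0}2^{-l}|J|\lc1$. This proves \eqref{e:dual}.
\end{proof}

By density, Proposition \ref{p:weak} gives the weak type estimate at every point $(\frac1{p_1},\frac1{p_2})$ of the open set
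\[
\Big\{0<\frac1{p_1},\frac1{p_2}<1,\quad\frac1{p_1}+\frac1{p_2}<\frac32\Big\}.
\]
By the multilinear Marcinkiewicz theorem (see \cite[Section 7.2]{Gra14}), weak type estimates with $\frac1p=\frac1{p_1}+\frac1{p_2}$ at the vertices of a nondegenerate triangle imply the strong type estimates in its interior. Part (i) of Theorem \ref{t:mono} follows.

\subsection{Sharpness of the exponent $2/3$}

We use the random sign example which goes back to Lacey \cite{Lac00}. For $S\subset\Z$ let
\[
U_S=\{\lfloor\xi_1\rfloor>\lfloor\xi_2\rfloor\}\cup\bigcup_{n\in S}[n,n+1)^2 .
\]
Then $\chi_{U_S}$ is monotone, and $m=\chi_{U_S}-\chi_{U_{\Z\setminus S}}=\sum_n\pm\chi_{[n,n+1)^2}$, with arbitrary signs. Take $\phi\neq0$ with $\hat\phi\in C_c^\infty(0,1)$, and let
\[
f_1(x)=f_2(x)=\phi(x)\sum_{n=1}^Ne^{2\pi inx}.
\]
Then $\|f_j\|_{p_j}\lc N^{1-1/p_j}$ and $T_m(f_1,f_2)=\phi^2\sum_{n=1}^N\pm e^{4\pi inx}$. By Khintchine's inequality, the latter has $L^p$ quasi-norm at least $cN^{1/2}$ for some choice of signs. A uniform bound \eqref{e:main} therefore forces $\frac12\leq2-\frac1p$. This proves part (ii) of Theorem \ref{t:mono}.

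\section{Proofs of Theorem \ref{t:convex} and Corollary \ref{c:comm}}\label{s:convex}

\subsection{Convex sets}

Let $1<p_1,p_2,p<\infty$, and put $p_3=p'$ and $\xi_3=-\xi_1-\xi_2$. Estimate \eqref{e:main} is equivalent to
\begin{equation}\label{e:tri}
\Big|\iint m\,\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)\,d\xi_1d\xi_2\Big|\lc\|m\|_\infty\prod_{j=1}^3\|f_j\|_{p_j}.
\end{equation}
Any two of $\xi_1,\xi_2,\xi_3$ can serve as coordinates here. So by Theorem \ref{t:mono}, \eqref{e:tri} holds whenever $m$ is monotone in some ordered pair $(\xi_i,\xi_j)$, $i\neq j$. By the theorem of M. Riesz, it remains true if such a symbol is multiplied by $\chi_J(\xi_1)$ for an interval $J$.

By a limiting argument we may assume that $\K$ is bounded and open. Then
\[
\K=\{\xi_1\in J_0,\ \gamma_-(\xi_1)<\xi_2<\gamma_+(\xi_1)\},
\]
where $J_0$ is an interval, $\gamma_-$ is convex and $\gamma_+$ is concave. The derivatives of $\gamma_\pm$ are monotone. Hence $\chi_\K$ is, almost everywhere, a signed sum of at most six functions
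\[
\chi_J(\xi_1)\,\chi_{\{\xi_2<\gamma(\xi_1)\}},
\]
where on the interval $J$ one of the following holds.

\begin{enumerate}[(a).]
\item $\gamma'\geq0$. Extend $\gamma$ by $-\infty$ to the left of $J$ and by $+\infty$ to the right. Then the second factor is monotone in $(\xi_1,\xi_2)$.
\item $\gamma'\leq-1$. The condition reads $\xi_3>-\xi_1-\gamma(\xi_1)$, and the right side is nondecreasing. Extend the right side as in (a). Then the second factor is monotone in $(\xi_3,\xi_1)$.
\item $-1\leq\gamma'\leq0$. Extend $\gamma$ continuously by constants. The set $\{\xi_2<\gamma(\xi_1)\}$ is then preserved by translation in the directions $(-1,0)$ and $(1,-1)$. The first increases $\xi_3$ and fixes $\xi_2$. The second decreases $\xi_2$ and fixes $\xi_3$. So the second factor is monotone in $(\xi_3,\xi_2)$.
\end{enumerate}
In each case \eqref{e:tri} holds, which proves part (i) of Theorem \ref{t:convex}.

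For part (ii), suppose that \eqref{e:main} holds for one disc. By translation and dilation it holds for all discs with the same constant. By Fatou's lemma it holds for all half-planes. Write $\Delta_+=\Delta_{[0,\infty)}$. The three degenerate half-planes give the operators
\[
\Delta_+(f_1f_2),\qquad(\Delta_+f_1)f_2,\qquad f_1(\Delta_+f_2).
\]
The first decays like $1/|x|$ when $\int f_1f_2\neq0$. Hence $p>1$, and so $p_1,p_2>1$. Since $\Delta_+$ is unbounded on $L^\infty$, the other two force $p_1,p_2<\infty$. The proof of Theorem \ref{t:convex} is complete.

\subsection{Commutators}

Let $m$ be as in Corollary \ref{c:comm} and put $\tilde m(\xi_1,\xi_2)=m(-\xi_2,\xi_1)$. Then $\tilde m$ is monotone, and
\[
\int\C_m[b,f]\,h=\int T_{\tilde m}(f,h)\,b
\]
for Schwartz functions $b,f,h$. We have $\frac1{p_1}+\frac1{p'}=\frac1{q'}$ and $1\leq q'<\infty$. By Theorem \ref{t:mono}, the right side is at most $C\|m\|_\infty\|f\|_{p_1}\|h\|_{p'}\|b\|_q$ in absolute value. This proves the corollary. The same identity defines $\C_m[b,f]$ for arbitrary $b\in L^\infty$.

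\begin{remark}
Theorem \ref{t:mono} leaves the endpoint $p=2/3$ open, since the inequalities in \eqref{e:exp} are strict. We also make no claim about the maximal operator $\sup_{R>0}|T_{\chi_{R\K}}(f_1,f_2)|$, because our argument needs the curve to be independent of $x$.
\end{remark}

\end{document}
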